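\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}

\begin{document}
\title{The Geography of Simply Connected Double Planes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A double plane is a smooth complex projective surface with a rational map of degree $2$ onto $\PP^2$. The constructions of Persson, Xiao and Chen give simply connected double planes of general type whose slopes $K^2/\chi$ go up to about $8.757$.

We prove that every pair of integers $(\chi,K^2)$ with $2\chi-6\le K^2\le 9\chi-10^9$ is realized by a simply connected minimal double plane of general type. This determines the geography of these surfaces outside a strip of bounded width along the Bogomolov--Miyaoka--Yau line. Without the condition on the fundamental group, we find minimal double planes with arbitrarily large $\chi$ on every line $K^2=9\chi-c$ with $c\ge1$.
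\end{abstract}

\section{Introduction}

Let $S$ be a minimal complex surface of general type and put $\chi=\chi(\OO_S)$. The inequalities of Noether and of Bogomolov--Miyaoka--Yau (\cite{miyaoka,yau}) read $2\chi-6\le K_S^2\le9\chi$. If $K_S^2=9\chi$, then $S$ is a ball quotient and has infinite fundamental group. The geography problem asks which pairs $(\chi,K^2)$ occur in a given class of surfaces (see \cite[VII.8]{bhpv}).

Much of what is known comes from double covers of rational surfaces. With them, Persson \cite[Theorem~3]{persson} realizes all pairs with $2\chi-6\le K^2\le 8\chi-O(\chi^{2/3})$ by simply connected surfaces. The region $K^2>8\chi$ of positive signature is harder. The first simply connected surfaces in it are due to Moishezon and Teicher \cite{mt}, and Xiao \cite{xiao} shows that it contains surfaces with a hyperelliptic fibration. Chen \cite{chen} fills a sector reaching the slope $K^2/\chi=18644/2129\approx8.757$, up to an error $O(\chi^{2/3})$, by simply connected surfaces with a hyperelliptic pencil. Slightly larger slopes of simply connected surfaces appear in \cite{ppx,urzua}. Finally, Roulleau and Urz\'ua \cite{ru} prove that such slopes are dense in $[8,9]$. They use cyclic covers whose degree tends to infinity, and their theorem concerns slopes rather than individual pairs.

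In this article we study the geography of \emph{double planes}, that is, of surfaces whose function field is a quadratic extension of that of $\PP^2$. The results above leave open whether a simply connected double plane has to satisfy a stronger inequality than $K^2<9\chi$, and which pairs beyond Chen's sector occur. The degree of the cover is now fixed, so that any gain in slope must come from the singularities of the branch curve. We show that, up to an additive constant, there is no further restriction.

\begin{thm}\label{thm:main}
Let $x$ and $y$ be integers such that
$$2x-6\le y\le 9x-10^9.$$
Then there is a simply connected minimal double plane $S$ of general type with $\chi(\OO_S)=x$ and $K_S^2=y$. Moreover, $S$ can be chosen with odd intersection form.
\end{thm}

In this range the intersection form is indefinite, so Freedman's theorem \cite{freedman} gives the following consequence.

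\begin{cor}
Every simply connected minimal surface of general type with odd intersection form and $K^2\le9\chi-10^9$ is homeomorphic to a minimal double plane of general type.
\end{cor}

Some positive constant is needed in Theorem~\ref{thm:main}, and we have not tried to optimize it. For instance, the line $K^2=9\chi-629$ already carries infinitely many simply connected double planes (see Remark~\ref{rem:629}). If the fundamental group is allowed to be arbitrary, we reach every line parallel to $K^2=9\chi$ and below it.

\begin{thm}\label{thm:lines}
For every integer $c\ge1$ and every odd integer $n\ge5$, there is a minimal double plane of general type with $\chi=c(21n^2-3)$ and $K^2=9\chi-c$.
\end{thm}

We do not decide whether a double plane can have $K^2=9\chi$.

Here is an outline of the proofs. In Section~\ref{sec:branch} we write down a curve $B\subset\PP^1\times\PP^1$ of bidegree $(9,5)$. We pull it back by a rational function $\varphi$ on the first factor and by a fixed Belyi map $\beta\colon C\to\PP^1$ on the second, where $C$ is hyperelliptic of genus $4$. The double cover of $\PP^1\times C$ branched along the resulting curve and some fibers is irregular. However, if $\varphi$ is odd, it has a second involution whose quotient is a double plane (see Proposition~\ref{prop:quotient}), and a parity condition makes this quotient simply connected (see Proposition~\ref{prop:pi1}). The difference $9\chi-K^2$ stays bounded as $\deg\varphi$ grows, provided $\varphi$ has ramification indices $4,4,2$ over $1,-1,\infty$ with boundedly many exceptions. Ramification of $\varphi$ over $\pm7$ changes the invariants by vectors which generate $\ZZ^2$. In Section~\ref{sec:proof} we combine these facts to reach every lattice point. The functions $\varphi$ are constructed by a monodromy argument in Section~\ref{sec:lemmas}.

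Several of the ideas have earlier sources. Adjusting the invariants by non-simple singularities of the branch curve is the method of \cite{persson,chen}. Pulling back by isogenies, so that the error terms become negligible, goes back to Hirzebruch \cite{hirzebruch} and is central in \cite{ru}. The curve $B$ is modelled on ball quotients of Livn\'e \cite{livne} and Deligne--Mostow \cite{dm} (see Remark~\ref{rem:origin}). The rational surface $(\PP^1\times C)/\ZZ_2$ belongs to the standard examples of nodal rational surfaces in \cite{dmp}.

\paragraph{Notation and conventions}
We work over $\CC$. For a smooth projective surface $X$ we write
$$I(X):=(\chi(\OO_X),K_X^2)\in\ZZ^2.$$
Linear equivalence is denoted by $\equiv$. Fibrations have connected fibers. A \emph{$d$-fold point over $u_0$} of a map of curves is a preimage of $u_0$ with ramification index $d$. We fix the vectors
$$g_3:=(2,2),\qquad g_4:=(3,6),\qquad g_5:=(4,9).$$

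\section{Known results on double covers and fibrations}\label{sec:known}

The material of this section is standard, and we put it in the form in which it will be used.

Let $Y=\PP^1\times C$, where $C$ is any smooth projective curve. Let $D\equiv2L$ be a reduced curve on $Y$, and let $V$ be the minimal resolution of the double cover defined by $D$ and $L$. By the theory of the canonical resolution (\cite[III.7 and V.22]{bhpv}),
\begin{equation}\label{eq:double}
I(V)=\Bigl(2\chi(\OO_Y)+\tfrac12L(K_Y+L),\ 2(K_Y+L)^2\Bigr)-\sum_{o\in\mathrm{Sing}(D)}\delta(o),
\end{equation}
where $\delta(o)\in\ZZ^2$ depends only on the germ of $D$ at $o$. Blowing up a point where the branch curve has multiplicity $2k$ or $2k+1$ contributes $(k(k-1)/2,\,2(k-1)^2)$, and the exceptional curve joins the branch curve in the odd case. Double points of the branch curve give rational double points of the cover and contribute nothing.

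Let $\Phi$ be the fiber of $Y\to\PP^1$ through $o$. Blow up $o$, then the point where the exceptional curve meets the strict transform of $\Phi$, and so on, $J$ times in all. Denote by $E_1,\dots,E_J$ the resulting chain of curves, and by $\mu_i$ the multiplicity of the strict transform of $D$ at the $i$-th center. We say that $o$ has \emph{type} $[\mu_1,\dots,\mu_J]$ if $\mu_J\ge3$, every odd value occurs an even number of times among the $\mu_i$, and the last strict transform $D'$ of $D$ has at most double points over $o$.

\begin{lem}\label{lem:type}
Assume that $o$ has type $[\mu_1,\dots,\mu_J]$.
\begin{enumerate}[\upshape (a)]
\item The vector $\delta(o)$ is the sum of $(k(k-1)/2,\,2(k-1)^2)$ over the entries $2k$, and of $(k^2,(2k-1)^2)$ over the pairs $2k+1,2k+1$ into which the odd entries are divided.
\item The degree of $K_V$ on the curve lying over $E_J$ is $\mu_J-2$.
\item If $\Phi\not\subset D$ and $o$ is the only singular point of $D$ on $\Phi$, then the degree of $K_V$ on the curve lying over the strict transform of $\Phi$ is $(2K_Y+D)\Phi-\sum_i(\mu_i-2)$.
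\end{enumerate}
\end{lem}
\begin{proof}
The sequence $\mu_i$ is non-increasing, so the odd entries split into adjacent pairs $\mu_i=\mu_{i+1}$. The new branch curve consists of $D'$ and the curves $E_i$ for which $i$ is the first index of a pair. Such an $E_i$ is a $(-2)$-curve with $D'E_i=\mu_i-\mu_{i+1}=0$. It is therefore a connected component of the branch curve, and a $(-1)$-curve lies over it. Contract these $(-1)$-curves, and call the result $V'$. Over $o$ it has only rational double points.

Let $K$ be the canonical class of the blowup of $Y$. Let $E$ be one of the remaining $E_j$, or the strict transform of $\Phi$ in case (c). Each branch curve $E_i$ meeting $E$ adds $1$ to the canonical degree of the curve over $E$, and the contraction takes it away again. So the degree of $K_{V'}$ on the curve over $E$ is $(2K+D')E$. For $E=E_j$ this is $\mu_j-\mu_{j+1}$ if $j<J$, and $\mu_J-2$ if $j=J$. If the curve over $E_j$ is reducible, its two components are exchanged by the covering involution. Hence $K_{V'}$ is non-negative on every curve over $o$, and over $o$ the surface $V$ is the crepant resolution of $V'$. This proves (b) and (c).

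At the two centers belonging to a pair $2k+1,2k+1$, the branch curve has multiplicities $2k+1$ and $2k+2$. Taking the contraction into account, the pair contributes $(k^2,\,2(k-1)^2+2k^2-1)=(k^2,(2k-1)^2)$. This proves (a).
\end{proof}

\begin{lem}\label{lem:minimal}
Let $X$ be a smooth projective surface with $\chi(\OO_X)\ge2$, and let $X\to\PP^1$ be a fibration with general fiber $F$. Assume that no fiber contains a $(-1)$-curve and that $K_X^2\ge(K_XF)^2>0$. Then $X$ is minimal of general type.
\end{lem}
\begin{proof}
Since $p_g(X)>0$ and $K_X^2>0$, the surface is of general type. Suppose that it differs from its minimal model $X_0$. Every $(-1)$-curve meets $F$, so the image $F_0\subset X_0$ of $F$ satisfies $F_0^2\ge1$ and $0\le K_{X_0}F_0<K_XF$. The Hodge index theorem gives $K_X^2<K_{X_0}^2\le(K_{X_0}F_0)^2<(K_XF)^2$, a contradiction.
\end{proof}

\begin{lem}[cf.~Lemma~1.5 of \cite{nori}, and \cite{xiaopi1}]\label{lem:nori}
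Let $X\to\PP^1$ be a fibration of a smooth projective surface such that every fiber has a component of multiplicity $1$. Then $\pi_1(F)\to\pi_1(X)$ is surjective for every fiber $F$.
\end{lem}
\begin{proof}
For a general fiber this is \cite[Lemma~1.5~C]{nori}. An arbitrary fiber is a deformation retract of a neighborhood which contains a general fiber.
\end{proof}

\section{The branch curve and the quotient surfaces}\label{sec:branch}

Let $(u,w)$ be coordinates on $\PP^1\times\PP^1$, and set
$$Q_\pm(u,w):=\bigl(u^2-1\pm2(u-w)\bigr)^2-8(1\pm u)(u-w)^2 .$$
Then $Q_-(u,w)=Q_+(-u,-w)$ and
\begin{equation}\label{eq:Q}
Q_+=u^4-4u^3-6u^2-4u+1+4(3u^2+2u+1)w-4(2u+1)w^2 .
\end{equation}
Let $B$ be the curve $(u-w)Q_+Q_-=0$. It has degree $9$ in $u$ and degree $5$ in $w$, and it is invariant under $(u,w)\mapsto(-u,-w)$.

\begin{lem}\label{lem:B}
\begin{enumerate}[\upshape (a)]
\item If $u_0\notin\{\pm1,\infty\}$, the line $u=u_0$ meets $B$ in five distinct points, hence transversely. If $u_0\in\{\pm1,\infty\}$, it meets $B$ only at $(u_0,u_0)$.
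\item Away from these three points, the lines $w=-1$, $w=1$ and $w=\infty$ meet $B$ exactly at $(7,-1)$, $(-7,1)$ and $(\pm\frac12,\infty)$, and they do so transversely.
\item Put $s=u-1$ and $\alpha=1-w$. At $(1,1)$ the curve $B$ has eight Puiseux roots $s=s(\alpha)$. Their leading terms are given by
$$s^3=16\alpha,\qquad s^3=-\tfrac12\alpha^2,\qquad s=-\alpha,\qquad s=-\tfrac34\alpha .$$
\item At $(\infty,\infty)$ the curve $B$ has seven Puiseux roots $u=u(w)$. One is $u=w$, and the leading terms of the others are given by $u^3=\pm8w^2$.
\end{enumerate}
\end{lem}
\begin{proof}
Put $A=u^2-1$ and $d=u-w$, so that $Q_\pm=A^2\pm4Ad-4(1\pm2u)d^2$. The discriminant with respect to $d$ is $32(1\pm u)A^2$. We have $Q_++Q_-=2A^2-8d^2$ and $Q_+-Q_-=8d(A-2ud)$. It follows that two of $d,Q_+,Q_-$ can vanish together at a point of $\CC^2$ only if $A=0$. For finite $u$, the curve $Q_\pm=0$ meets $w=\infty$ only at $u=\mp\frac12$, and transversely. This proves the first half of (a). For $u_0=\pm1$ the equation of $B$ restricts to a nonzero multiple of $d^5$. The case $u_0=\infty$ follows because the equation is monic in $u$.

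By \eqref{eq:Q} we have $Q_+(u,1)=(u-1)^4$ and $Q_+(u,-1)=(u+1)^3(u-7)$. Together with the symmetry, this gives the rest of (b).

For (c), apply the Newton polygon to
$$u-w=s+\alpha,\qquad Q_+=s^4-4\alpha s(3s+4)-4\alpha^2(2s+3),\qquad Q_-=(s^2-2\alpha)^2+8s(s+\alpha)^2 .$$
The terms on the polygons of $Q_+$ and $Q_-$ are $s^4-16\alpha s-12\alpha^2$ and $8s^3+4\alpha^2$. Likewise, by \eqref{eq:Q}, the terms of $Q_\pm$ on the polygon at $(\infty,\infty)$ are $u^4\mp8uw^2$, which gives (d).
\end{proof}

From now on $C$ is the hyperelliptic curve
$$\eta^2=\frac{(1-t^2)^6-1}{t^2},\qquad\text{and}\qquad \beta:=\frac{t\eta}{(1-t^2)^3}\colon C\to\PP^1 .$$
The equation of $C$ has on its right-hand side a polynomial of degree $10$ with distinct roots, so $g(C)=4$. Denote by $H$ the class of a fiber of $t\colon C\to\PP^1$.

\begin{lem}\label{lem:C}
The map $\beta$ has degree $12$. It has one $12$-fold point over each of $1$ and $-1$, four $3$-fold points over $\infty$, and no other ramification. Its fibers belong to $|6H|$. It vanishes at the Weierstrass points and changes sign under the hyperelliptic involution.
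\end{lem}
\begin{proof}
The last sentence is clear. The identity $\beta^2=1-(1-t^2)^{-6}$ shows that the poles of $\beta$ are the four points with $t=\pm1$, each of order $3$. It also shows that $\beta^2-1$ vanishes to order $12$ at the two points with $t=\infty$, where $\beta$ takes opposite values. These points contribute $8+22=30$ to the ramification divisor, whose degree is $6+24=30$ by the Riemann--Hurwitz formula.
\end{proof}

\begin{rem}\label{rem:origin}
The roots of $Q_\pm$ are the $u$-coordinates of the points $P\ne(\pm1,0)$ with $3P=(\pm1,0)$ on the elliptic curve $y^2=(u^2-1)(u-w)$. The indices $12,12,3$ of $\beta$, and the indices $4,4,2$ used below, are weights of the Deligne--Mostow orbifold attached to $\frac1{12}(2,4,4,7,7)$ in \cite{dm}. Branching along division points follows Livn\'e's double cover of the elliptic modular surface of level $12$ in \cite{livne}. This explains our choices, but the proofs do not use it.
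\end{rem}

Let $\varphi(v)$ be an odd rational function with simple poles at $0$ and $\infty$. Its degree $m$ is even, because the other poles come in pairs $\pm v$. Let $Z\subset\CC^*$ be a set of $2h$ points with $Z=-Z$. We call the pair $(\varphi,Z)$ \emph{admissible} if the following conditions hold.
\begin{enumerate}[\upshape (i)]
\item The ramification indices of $\varphi$ belong to $\{1,2,4\}$ over $\pm1$, to $\{1,2\}$ over $\infty$ and to $\{1,3,4,5\}$ over $\pm7$. Over $\pm\frac12$ the map $\varphi$ is unramified.
\item The points of $Z$ lying over $\{\pm1,\pm7,\pm\frac12,\infty\}$ are exactly the $2$-fold points of $\varphi$ over $\pm1$.
\end{enumerate}
Denote by $a_d$, $b_d$ and $\gamma_d$ the numbers of $d$-fold points of $\varphi$ over $1$, $\infty$ and $7$ respectively. Since $\varphi$ is odd, $a_d$ and $\gamma_d$ also count the $d$-fold points over $-1$ and $-7$.

For the rest of this section, fix an admissible pair and put
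$$Y:=\PP^1\times C,\qquad D:=(\varphi\times\beta)^*B+Z\times C,\qquad N:=\tfrac92m+h .$$
The curve $D$ is reduced. By Lemma~\ref{lem:C}, $D\equiv2L$ with $L:=\OO_{\PP^1}(N)\boxtimes\OO_C(15H)$. Let $V$ be the minimal resolution of the corresponding double cover.

\begin{prop}\label{prop:sing}
The singular points of $D$, other than nodes, are the following points $(v,p)$. Here $d$ is the ramification index of $\varphi$ at $v$.
$$
\begin{array}{c|c|c|l|c}
(\varphi(v),\beta(p)) & d & \text{number} & \text{type} & \delta\\ \hline
\pm(1,1) & 4 & 2a_4 & [32,20,8] & (171,630)\\
\pm(1,1) & 2 & 2a_2 & [17,17,11,11,5,5] & (93,315)\\
\pm(1,1) & 1 & 2a_1 & [8,8,8,8,5,5,5,5] & (32,90)\\
(\infty,\infty) & 2 & 4b_2 & [14] & (21,72)\\
(\infty,\infty) & 1 & 4b_1 & [7,7] & (9,25)\\
\pm(7,-1) & 3 & 2\gamma_3 & [3,3,3,3] & g_3\\
\pm(7,-1) & 4 & 2\gamma_4 & [4,4,4] & g_4\\
\pm(7,-1) & 5 & 2\gamma_5 & [5,5] & g_5
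\end{array}
$$
Summing over these points, we have
\begin{equation}\label{eq:IV}
I(V)=(33N-36,\ 144N-288)-\sum\delta .
\end{equation}
\end{prop}
\begin{proof}
Let $(v,p)$ be a point of $D_0:=(\varphi\times\beta)^*B$. We use local coordinates $z$ at $v$ and $\tau$ at $p$. Then $\Phi=\{z=0\}$, and each blowup in the definition of the type is the substitution $z\mapsto z\tau$.

Assume first that $\varphi(v)\notin\{\pm1,\infty\}$. By Lemma~\ref{lem:B}~(a), $B$ is locally a graph over the $u$-line. If $\beta$ is unramified at $p$, then $D_0$ is smooth and transverse to $\Phi$. So $D$ has a node if $v\in Z$ and is smooth otherwise. If $\beta$ is ramified at $p$, we are over one of the points of Lemma~\ref{lem:B}~(b), and $v\notin Z$. Over $(\pm\frac12,\infty)$ the curve $D$ is $z=\tau^3$ in suitable coordinates, which is smooth. Over $\pm(7,-1)$ it is $z^d=\tau^{12}$. This gives the last three rows; for $d=5$, two blowups leave the double point $z^5=\tau^2$.

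Over $(1,1)$, choose the coordinates so that $s=z^d$ and $\alpha=\tau^{12}$. By Lemma~\ref{lem:B}~(c), $D_0$ consists of smooth branches $z=c\tau^j+\cdots$ with $c\neq0$. There are $3d$ branches with $j=4/d$, another $3d$ with $j=8/d$, and $2d$ with $j=12/d$. For each $j$ the coefficients $c$ are distinct. The curve $D$ has the extra branch $z=0$ exactly when $d=2$. This gives the first three rows; for $d=1$, eight blowups leave one double point. The point $(-1,-1)$ is symmetric to $(1,1)$.

Over $(\infty,\infty)$, take $1/u=z^d$ and $1/w=\tau^3$. By Lemma~\ref{lem:B}~(d), $D$ consists of $z^d=\tau^3$ and six curves $z^d=c\tau^2+\cdots$ with distinct $c\ne0$. For $d=2$ these form an ordinary cusp and twelve smooth branches, all with different tangents. For $d=1$ they are seven smooth branches which are separated by the second blowup. This gives the two remaining rows.

The values of $\delta$ follow from Lemma~\ref{lem:type}~(a). Finally, $\chi(\OO_Y)=-3$, and $L$ and $K_Y+L$ have bidegrees $(N,30)$ and $(N-2,36)$. So \eqref{eq:IV} is \eqref{eq:double}.
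\end{proof}

The involution $\iota\colon(v,t,\eta)\mapsto(-v,t,-\eta)$ of $Y$ preserves $D$. Its fixed points are the $20$ points $(0,p)$ and $(\infty,p)$, where $p$ is a Weierstrass point. They lie over $(u,w)=(\infty,0)\notin B$, so none of them is on $D$.

\begin{prop}\label{prop:quotient}
The involution $\iota$ lifts to an involution $\sigma$ of $V$ which has no fixed point if $N$ is even. If $N$ is odd, its fixed locus consists of the $20$ points over the ten points $(\infty,p)$. Let $S$ be the minimal resolution of $V/\sigma$. Then:
\begin{enumerate}[\upshape (a)]
\item $\CC(S)$ is a quadratic extension of $\CC(t,v\eta)$, so $S$ is a double plane;
\item $2I(S)=I(V)$ if $N$ is even, and $2I(S)=I(V)+(5,0)$ if $N$ is odd;
\item the intersection form of $S$ is odd;
\item if $\chi(\OO_V)\ge2$ and $K_V^2\ge72^2$, then $S$ is minimal of general type.
\end{enumerate}
\end{prop}
\begin{proof}
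The bundle $\OO_C(15H)$ is pulled back from the $t$-line. So the hyperelliptic involution acts on it, trivially on the fibers at the Weierstrass points. Let $v\mapsto-v$ act on $\OO_{\PP^1}(N)$ so that it is $-1$ on the fiber at $0$; it is then $(-1)^{N+1}$ on the fiber at $\infty$. We obtain an action of $\iota$ on $L$. The section of $L^{\otimes2}$ defining $D$ is an eigenvector. It is invariant, because it does not vanish at the fixed points, where the action on $L^{\otimes2}$ is trivial. Hence $\iota$ acts on the double cover, and thus on $V$, with the stated fixed points.

The field of $\iota$-invariants of $\CC(Y)$ is $\CC(t,v\eta)$, which gives (a). The surface $V/\sigma$ has only nodes, and $K_V$ is the pullback of its canonical class. So $K_V^2=2K_S^2$. If $f$ is the number of fixed points, the holomorphic Lefschetz formula gives $\chi(\OO_V)=2\chi(\OO_S)-f/4$. This proves (b).

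Since $b_1\ge2$, the curve $D$ has a point of type $[7,7]$. By Lemma~\ref{lem:type}~(b), over this point there is a curve of canonical degree $5$. It avoids the fixed points of $\sigma$, so its direct image on $S$ also has canonical degree $5$, and hence odd self-intersection number. This proves (c).

A general fiber $F$ of the fibration $V\to\PP^1$ given by $v$ is a double cover of $C$ with $60$ branch points, so $K_VF=72$. A component of a fiber either dominates $C$ or is exceptional for the minimal resolution. In neither case is it a $(-1)$-curve. Under the assumptions of (d), $K_V$ is nef and big by Lemma~\ref{lem:minimal}, and therefore so is $K_S$.
\end{proof}

\begin{prop}\label{prop:pi1}
Assume that $N$ is odd and that $Z$ contains a point $v_0$ with $\varphi(v_0)\notin\{\pm1,\pm7,\pm\frac12,\infty\}$, and that $a_2=0$. Then $S$ is simply connected.
\end{prop}
\begin{proof}
Consider first the fibration $V\to\PP^1$ given by $v$. Over a point outside $Z$, the components which dominate $C$ have multiplicity $1$. Since $a_2=0$, each fiber of $Y\to\PP^1$ over a point of $Z$ meets the rest of $D$ transversely in $60$ points. So the corresponding fiber of $V$ is $2\Sigma+A_1+\dots+A_{60}$. Here $\Sigma$ maps isomorphically to $C$, and the $A_i$ are disjoint $(-2)$-curves, each meeting $\Sigma$ once. Lemma~\ref{lem:nori}, applied to the fiber over $v_0$, shows that $\pi_1(\Sigma)\to\pi_1(V)$ is surjective. Its composition with $\pi_1(V)\to\pi_1(C)$ is an isomorphism. Hence $\pi_1(V)\cong\pi_1(C)$, and every loop in a fiber of $V\to C$ is contractible in $V$.

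Now consider the fibration $S\to\PP^1$ given by $t$. Away from the ten branch values of $C\to\PP^1$, its fibers are copies of fibers of $V\to C$. These have a component of multiplicity $1$, because $\Sigma$ is a section. Over each branch value, $V/\sigma$ has a node, because $N$ is odd. Near the corresponding fixed point, $(1/v,\eta)$ are coordinates on $V$ on which $\sigma$ acts by $-1$, and $\eta^2$ is a local coordinate on the $t$-line. The function $\eta^2$ vanishes to order $1$ along the exceptional curve of the node. So Lemma~\ref{lem:nori} applies again, and $\pi_1(S)$ is generated by loops in a general fiber.

Such loops lift to a fiber of $V\to C$. The lifts are contractible in $V$, hence in the blowup of $V$ at the fixed points of $\sigma$. This blowup maps to $S$, so $\pi_1(S)=1$.
\end{proof}

\section{The proofs of the main theorems}\label{sec:proof}

We begin with the surfaces of large slope.

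\begin{prop}\label{prop:high}
Let $k,l,\gamma_3,\gamma_4,\gamma_5\ge0$ be integers, and let $e\ge8$ be an even integer with $3\gamma_3+4\gamma_4+5\gamma_5\le e-4$. Then there is a simply connected minimal double plane $S$ of general type, with odd intersection form, such that
\begin{equation}\label{eq:high}
I(S)=\bigl(\tfrac{97}2e+1,\ 368e-72\bigr)+k(168,1512)+l(33,144)-\sum_{d=3}^5\gamma_dg_d .
\end{equation}
\end{prop}
\begin{proof}
Lemma~\ref{lem:phi} provides a function $\varphi$ satisfying (i), with the given numbers $\gamma_d$ and with
$$m=16k+2e,\qquad a_1=b_1=2e,\qquad a_2=0,\qquad a_4=4k,\qquad b_2=8k .$$
Let $Z$ consist of $h=2l+1$ general pairs $\pm v$. Then $(\varphi,Z)$ is admissible, and $N=72k+9e+2l+1$ is odd. By Proposition~\ref{prop:sing},
\begin{align*}
I(V)&=(33N-36,\,144N-288)-8k(171,630)-4e(32,90)\\
&\qquad-32k(21,72)-8e(9,25)-2\textstyle\sum\gamma_dg_d\\
&=(97e-3,\,736e-144)+k(336,3024)+l(66,288)-2\textstyle\sum\gamma_dg_d .
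\end{align*}
Both coordinates of $\sum\gamma_dg_d$ are at most $2(e-4)$. So $\chi(\OO_V)\ge2$ and $K_V^2\ge732e-128>72^2$. Now apply Propositions~\ref{prop:quotient} and~\ref{prop:pi1}.
\end{proof}

\begin{rem}\label{rem:629}
For $e=8$ and $l=\gamma_3=\gamma_4=\gamma_5=0$ we get $\chi=168k+389$ and $K^2=9\chi-629$.
\end{rem}

For small slopes we use pencils of genus $2$ and $5$. The pairs obtained in this way lie in the region treated by Persson \cite{persson}. We include a short construction so that all the properties in Theorem~\ref{thm:main} are verified.

\begin{prop}\label{prop:low}
Let $N,\gamma_3,\gamma_4,\gamma_5\ge0$ be integers with $3\gamma_3+4\gamma_4+5\gamma_5\le4N-5$. Let $(x,y)$ be one of the pairs
\begin{enumerate}[\upshape (a)]
\item $(2N-1,\,4N-8)-\gamma_3(1,1)-\gamma_4(1,2)$, where $\gamma_5=0$;
\item $(5N-4,\,16N-32)-\sum_{d=3}^5\gamma_dg_d$, where $\gamma_4>0$.
\end{enumerate}
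If $x\ge2$ and $y\ge64$, then $(x,y)=I(S)$ for a simply connected minimal double plane $S$ of general type with odd intersection form.
\end{prop}
\begin{proof}
Choose coprime polynomials $P_1,P_2$ of degree $2N$ such that $P_1P_2$ has $\gamma_d$ roots of multiplicity $d$ for $d=3,4,5$, and otherwise simple roots. To do so, assign multiple roots to $P_1$ as long as they fit. If some are left over, those assigned have total multiplicity at least $2N-4$, so the rest fit into $P_2$. Note that $P_1P_2$ has a simple root.

Put $r=6$ in case (a) and $r=12$ in case (b). Let $S$ be the minimal resolution of the double cover of $\PP^1\times\PP^1$ branched along $P_1(v)t^r+P_2(v)=0$. Over a $d$-fold root of $P_1P_2$ this curve has a single point, with local equation $z^d=\tau^r$. It is transverse to all other fibers of the projection to the $v$-line. For $r=6$ the singular points have types $[3,3]$ and $[4]$, with $\delta=(1,1)$ and $(1,2)$. For $r=12$ they are as in the last three rows of Proposition~\ref{prop:sing}. So $I(S)=(x,y)$ by \eqref{eq:double}.

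The general fiber $F$ of the fibration given by $v$ has $K_SF=r-4$. Each of the five types satisfies $\sum(\mu_i-2)\le r-4$. By Lemma~\ref{lem:type}~(c) and the minimality of the resolution, no fiber contains a $(-1)$-curve. So $S$ is minimal of general type by Lemma~\ref{lem:minimal}.

No fiber lies in the branch curve, so every fiber of $S$ has a component of multiplicity $1$. The fiber over a simple root consists of two smooth rational curves with one common point. Hence $\pi_1(S)=1$ by Lemma~\ref{lem:nori}.

In case (a), each of these two curves has canonical degree $1$. In case (b), the strict transform of the line over a $4$-fold root is disjoint from the branch curve. By Lemma~\ref{lem:type}~(c), each of the two curves over it has canonical degree $1$. So the intersection form is odd in both cases.
\end{proof}

\begin{lem}\label{lem:residue}
Let $\Lambda\subset\ZZ^2$ be a subgroup of finite index $M$. Every class in $\ZZ^2/\Lambda$ contains a vector $\sum_{d=3}^5\gamma_dg_d$ with $\gamma_d\ge0$ and $\gamma_3+\gamma_4+\gamma_5<M$.
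\end{lem}
\begin{proof}
The $g_d$ generate $\ZZ^2$, since $3g_4-2g_5=(1,0)$ and $2g_4-g_3-g_5=(0,1)$. So they generate the finite group $\ZZ^2/\Lambda$ as a monoid. The set of classes of sums of at most $j$ of them therefore grows strictly with $j$ until it is the whole group.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The assumption implies $x>10^8$. There are three cases.

\paragraph{Case 1: $2x-6\le y\le3.5x$.}
Put $\gamma_3=y-2x+6$. Choose $\gamma_4\in\{0,1\}$ and $N$ so that $x+\gamma_3+\gamma_4=2N-1$. Then $(x,y)$ is the pair in Proposition~\ref{prop:low}~(a). The condition $3\gamma_3+4\gamma_4\le4N-5$ is equivalent to $\gamma_3+2\gamma_4\le2x-3$, which holds because $\gamma_3\le1.5x+6$.

\paragraph{Case 2: $3.5x\le y\le4.6x$.}
The vectors $(5,16)$ and $g_4$ generate a subgroup of index $18$. By Lemma~\ref{lem:residue}, there are $\gamma_3,\gamma_5\ge0$ with $\gamma_3+\gamma_5\le17$ and $N,\gamma_4\in\ZZ$ such that
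$$(x',y'):=(x+4,\,y+32)+\gamma_3g_3+\gamma_5g_5=N(5,16)-\gamma_4g_4 .$$
We have $0\le x'-x\le72$ and $0\le y'-y\le185$. Therefore
$$18\gamma_4=5y'-16x'\ge1.5x-1152>0,\qquad 9(N-\gamma_4)=5x'-y'\ge0.4x-185 .$$
In particular $4N-5-4\gamma_4>85\ge3\gamma_3+5\gamma_5$, and Proposition~\ref{prop:low}~(b) applies.

\paragraph{Case 3: $4.6x\le y\le9x-10^9$.}
Put $e=130000$. The vectors $(168,1512)$ and $(33,144)$ generate a subgroup of index $25704$. By Lemma~\ref{lem:residue}, there are $\gamma_d\ge0$ with $\gamma_3+\gamma_4+\gamma_5<25704$ and $k,l\in\ZZ$ such that $(x,y)$ is the right-hand side of \eqref{eq:high}. Then $3\gamma_3+4\gamma_4+5\gamma_5\le e-4$, and
\begin{align*}
9x-y&=153\,l+\tfrac{137}2e+81-(16\gamma_3+21\gamma_4+27\gamma_5)<153\,l+10^7,\\
11y-48x&=8568\,k+1720e-840+(74\gamma_3+78\gamma_4+93\gamma_5)<8568\,k+2.3\cdot10^8 .
\end{align*}
Since $9x-y\ge10^9$ and $11y-48x\ge2.6x>2.6\cdot10^8$, both $l$ and $k$ are positive. So Proposition~\ref{prop:high} applies.
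\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lines}]
Let $\lambda_n$ be the function of Lemma~\ref{lem:lattes}. Put $\varphi(v)=\lambda_n\bigl(\frac12(v+v^{-1})\bigr)$ and $Z=\{1,-1\}$. The function $\varphi$ is branched only over $\pm1$ and $\infty$. The pair $(\varphi,Z)$ is admissible, with
$$m=2n^2,\qquad a_1=0,\qquad a_2=1,\qquad a_4=\tfrac12(n^2-1),\qquad b_1=2,\qquad b_2=n^2-1 .$$
Now $N=9n^2+1$ is even, and Proposition~\ref{prop:sing} gives
\begin{align*}
I(V)&=(297n^2-3,\,1296n^2-144)-2(93,315)-8(9,25)\\
&\qquad-(n^2-1)\bigl((171,630)+4(21,72)\bigr)\\
&=(42n^2-6,\,378n^2-56).
\end{align*}
For $n\ge5$ we have $K_V^2>72^2$. By Proposition~\ref{prop:quotient}, $S$ is a minimal double plane of general type with $I(S)=(21n^2-3,\,189n^2-28)$. This is the case $c=1$.

The map $V\to S$ is \'etale. So the fibers of $t\colon S\to\PP^1$ over the ten branch values of $C\to\PP^1$ are divisible by $2$ as divisors. Let $E$ be the double cover of the $t$-line branched at four of these values, with origin at a ramification point. An isogeny $E'\to E$ of degree $c$ induces a map $T\colon E'/{\pm1}\to E/{\pm1}$ of degree $c$ between projective lines. It is branched only over the four chosen values, with ramification indices at most $2$.

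Hence the normalization $S_c$ of the base change of $S$ by $T$ is an \'etale cover of $S$ of degree $c$. It is connected, because the fibers of $S\to\PP^1$ are connected. So $S_c$ is minimal of general type and $I(S_c)=c\,I(S)$. If $t'$ is a coordinate on $E'/{\pm1}$, then $\CC(S_c)$ is a quadratic extension of $\CC(t',v\eta)$. Thus $S_c$ is a double plane.
\end{proof}

\section{Lemmas on rational functions}\label{sec:lemmas}

This section is independent of the previous ones, apart from the notation $a_d,b_d,\gamma_d$ and condition (i) of Section~\ref{sec:branch}. The first lemma recalls the classical Latt\`es maps.

\begin{lem}\label{lem:lattes}
For each odd $n\ge1$ there is an odd rational function $\lambda_n$ of degree $n^2$ which is unramified outside the fibers over $1,-1,\infty$. It fixes these three points and is unramified at them. All its other points over $\pm1$ are $4$-fold, and all its other points over $\infty$ are $2$-fold.
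\end{lem}
\begin{proof}
Let $E=\CC/\ZZ[i]$ and let $u\colon E\to\PP^1$ be the quotient by multiplication by $i$. Normalize it by $u(0)=1$, $u(\frac{1+i}2)=-1$ and $u(\frac12)=u(\frac i2)=\infty$. These are the only branch values, with indices $4,4,2$. Define $\lambda_n$ by $\lambda_n(u(z))=u(nz)$. Multiplication by $n$ is \'etale of degree $n^2$ and fixes each $2$-torsion point, which gives the assertions on the degree and the ramification. Translation by $\frac{1+i}2$ commutes with multiplication by $i$ and by $n$. The automorphism of $\PP^1$ that it induces exchanges $\pm1$ and fixes $\infty$, so it is $u\mapsto-u$. Hence $\lambda_n$ is odd.
\end{proof}

\begin{lem}\label{lem:glue}
Let $\psi_0,\dots,\psi_r$ be nonconstant rational functions, and let $\Delta\subset\PP^1$ be a finite set. Then there is a rational function $\psi$ of degree $\sum\deg\psi_j$ such that, over each point of $\Delta$, the list of ramification indices of $\psi$ is the concatenation of the lists of the $\psi_j$.
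\end{lem}
\begin{proof}
View the disjoint union of the $\psi_j$ as a branched cover of $\PP^1$. Its monodromy is a tuple of permutations of the sheets with product $1$. For each $j\ge1$, choose a transposition exchanging a sheet of $\psi_0$ with a sheet of $\psi_j$. Append it twice to the tuple, at two new branch points outside $\Delta$. The product is still $1$, and the group generated is now transitive. By Riemann's existence theorem, the new tuple defines a connected cover with the required ramification over $\Delta$. Its Euler number is $2(r+1)-2r=2$, so it is $\PP^1$.
\end{proof}

\begin{lem}\label{lem:phi}
Let $k,\gamma_3,\gamma_4,\gamma_5\ge0$ and $e\ge4+3\gamma_3+4\gamma_4+5\gamma_5$ be integers. Then there is an odd rational function $\varphi$ of degree $16k+2e$, with simple poles at $0$ and $\infty$, which satisfies \textup{(i)}, has exactly $\gamma_d$ $d$-fold points over $7$ for $d=3,4,5$, and has
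$$a_1=b_1=2e,\qquad a_2=0,\qquad a_4=4k,\qquad b_2=8k .$$
\end{lem}
\begin{proof}
By Gauss's three squares theorem, $8k+3=n_1^2+n_2^2+n_3^2$ with $n_1,n_2,n_3$ odd and positive. Let $\varphi_1,\dots,\varphi_r$ be the list consisting of
\begin{itemize}
\item the functions $\lambda_{n_1},\lambda_{n_2},\lambda_{n_3}$;
\item $\gamma_d$ copies of $(7+2v^d)/(1+v^d)$, whose branch values are $7$ and $2$, for $d=3,4,5$;
\item $e-4-\sum d\gamma_d$ copies of the identity.
\end{itemize}
The sum of their degrees is $8k+e-1$. Taken together, they have $e-1$ simple points and $2k$ points of index $4$ over each of $1$ and $-1$. They have $e-1$ simple poles and $4k$ double poles. Over $7$ their ramification consists of $\gamma_d$ points of index $d$ for $d=3,4,5$, and over $-7$ and $\pm\frac12$ they are unramified.

Put $\psi_0(\xi)=(\xi+1)^2/\xi$, whose branch values are $0$ and $4$. Apply Lemma~\ref{lem:glue} to $\psi_0,\varphi_1^2,\dots,\varphi_r^2$ with $\Delta=\{0,\frac14,1,49,\infty\}$. We obtain a function $\psi$ of degree $16k+2e$ with the following properties.
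\begin{itemize}
\item All its zeros have even order. It has two simple poles, $e-1$ poles of order $2$ and $4k$ poles of order $4$.
\item Over $1$ it has $2e$ simple points and $4k$ points of index $4$.
\item Over $49$ its ramification consists of $\gamma_d$ points of index $d$ for $d=3,4,5$. Over $\frac14$ it is unramified.
\end{itemize}
Choose the coordinate $\xi$ on the source so that the simple poles are $0$ and $\infty$. Then all zeros and poles of $\xi\psi(\xi)$ have even order, so $\xi\psi(\xi)=R(\xi)^2$ for a rational function $R$. Set $\varphi(v):=R(v^2)/v$. This function is odd, and $\varphi(v)^2=\psi(v^2)$.

It follows that $\deg\varphi=\deg\psi$ and that $\varphi$ has simple poles at $0$ and $\infty$. A pole of $\psi$ of order $2d$ gives two poles of $\varphi$ of order $d$, so $b_1=2e$ and $b_2=8k$. For $u_0\ne0,\infty$, the map $v\mapsto v^2$ is a bijection from $\varphi^{-1}(u_0)$ to $\psi^{-1}(u_0^2)$ which preserves ramification indices. This gives the remaining assertions.
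\end{proof}

\end{document}
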